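\documentclass[12pt,oneside,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\1{\mathbf 1}
\def\cK{\mathcal K}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\cV{\mathcal V}
\def\cE{\mathcal E}
\def\cD{\mathcal D}
\def\cS{\mathcal S}
\def\HN{\mathfrak H_N}
\def\eps{\epsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title[BEC formation without a seed]{Trapped bosons in a quantized field and BEC formation without a seed in logarithmic time}
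\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $N$ trapped bosons, coupled with strength $\eta/\sqrt N$ to a massless quantized field in a bounded region, form a Bose--Einstein condensate (BEC) under the exact many-body dynamics. The field starts in the vacuum. The bosons start in an arbitrary state of bounded energy per particle, whose ground level may be empty. For every $\eps>0$, all large $N$ and all small $\eta$, with no relation between $N$ and $\eta$, the ground level holds a fraction $1-\eps$ of the particles at all times $t\ge C\eta^{-2}\log N$. This time scale is optimal. The main step is an escape estimate for excited condensates which remains valid after the mean field approximation has broken down.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We consider $N$ bosons in a trap $\Lambda\subseteq\R^3$, interacting with a quantized scalar radiation field. The Hilbert space is $\HN\otimes\mathcal F$, where $\HN$ is the $N$-fold symmetric tensor power of $\mathfrak h=L^2(\Lambda)$, and $\mathcal F$ is the Fock space over $L^2(\R^3)$ with vacuum $\Omega_f$. The Hamiltonian is
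\begin{equation}\label{eq:H}
H=\sum_{i=1}^N h_i+\frac{\eta^2}{2N}\sum_{i,j=1}^N v(x_i-x_j)+H_f
+\frac{\eta}{\sqrt N}\sum_{i=1}^N\big(a(g_{x_i})+a^*(g_{x_i})\big),
\end{equation}
where $h=-\Delta+V$, $H_f=d\Gamma(\omega)$, $\omega(\xi)=|\xi|$, $0<\eta\le1$, and
\[
g_x(\xi)=\zeta(x)\,\widehat w(\xi)\,e^{-i\xi\cdot x}.
\]
The function $\zeta$ marks the region in which the bosons interact with the field. For a gas in a bounded container one takes $\zeta=1$. We write
\[
U(t)=e^{-itH},\qquad \Psi_t=U(t)(\psi\otimes\Omega_f),\qquad \psi\in\HN,
\]
and denote by $\gamma_t$ the one-boson density matrix of $\Psi_t$, normalized to trace one. The eigenvalues of $h$ are $E_0<E_1<\cdots$, with real orthonormal eigenfunctions $\chi_j$.

\subsection{The resonance cascade and its seed}

As $N\to\infty$, the dynamics of \eqref{eq:H} on bounded time intervals is described by a Hartree equation coupled to a half-wave equation, as in \cite{LP}. For this system, with $\Lambda=\R^3$ and $\zeta=1$, Chen and Mezher \cite{CM1} showed that in the limit $\eta\to0$ the level occupations obey the cascade equation
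\begin{equation}\label{eq:cascade}
\partial_Tp_j=2\sum_{l\neq j}\sgn(l-j)\,\Gamma_{jl}\,p_jp_l,\qquad T=\eta^2t .
\end{equation}
In our normalization the Fermi Golden Rule coefficients are
\[
\Gamma_{jl}=\pi\int d\xi\,\Big|\int dx\,\chi_j(x)\chi_l(x)g_x(\xi)\Big|^2\,\delta\big(|\xi|-|E_j-E_l|\big).
\]
They proved that $p_0(T)\to1$ if $p_0(0)>0$. In \cite{CM2} they connected this result to the many-body dynamics and extended it to de Finetti mixtures. There the limits $N\to\infty$, $\eta\to0$, $T\to\infty$ are taken one after the other.

The condition $p_0(0)>0$ cannot be removed from \eqref{eq:cascade}, because an empty level stays empty. It requires that a positive fraction of the particles is in the ground level from the start, so that the initial state is already condensed in the sense of Penrose and Onsager \cite{PO}. The cascade thus explains the growth of an existing condensate. Our purpose is to show that the many-body dynamics also creates one, and to determine how long this takes.

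\subsection{Excited condensates and quantum fluctuations}

The obstacles are the excited condensates $p_k=1$, $k\ge1$, which are unstable equilibria of \eqref{eq:cascade}. Quantum fluctuations of size $N^{-1/2}$ should destroy them after a time of order $\eta^{-2}\log N$. At that time the mean field approximation fails. Moreover, the state which leaves one excited condensate may approach another, and no approximate description of it is available. We therefore need an escape estimate which holds for every history of the system.

We obtain it as follows. We cut the dynamics off to a neighborhood of $p_k=1$ at about $\log N$ successive times, and consider the response of an observable at the final time to a perturbation at an earlier time. Up to small errors, this response solves the linearized mean field equation. If a substantial part of the state survived all the cutoffs, the response would grow exponentially with the time difference. But it is $N$ times a commutator of bounded operators, so it cannot exceed $CN$. The errors are controlled by estimating all time-ordered correlations simultaneously. Only commutators at equal times have to be bounded in advance, and for this reason the argument has no upper limit on the time.

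\subsection{Main results}

\begin{assumption}\label{ass}
We impose the following conditions.
\begin{itemize}
\item[\textbf{(H1)}] \textbf{Trap:} $\Lambda$ is open and connected, $0\le V\in L^\infty_{\rm loc}(\Lambda)$, and $h$, with Dirichlet boundary conditions, has compact resolvent. The measurable function $\zeta:\Lambda\to[0,1]$ vanishes outside a bounded set.
\item[\textbf{(H2)}] \textbf{Spectrum:} The eigenvalues of $h$ are simple, the differences $E_j-E_l$ with $j\ne l$ are pairwise distinct, and $\Gamma_{jl}>0$ for all $j\neq l$.
\item[\textbf{(H3)}] \textbf{Interactions:} $v$ is real, even and continuous, with $\widehat v\in L^1$. Moreover, $\widehat w(\xi)=|\xi|^{-\nu}\widehat w_0(\xi)$, where $\widehat w_0$ is a real even Schwartz function and $\nu\in\{0,\frac12\}$.
\end{itemize}
\end{assumption}

\begin{remark}
The case $\nu=0$ is the infrared behavior in \cite{CM1}, and $\nu=\frac12$ is that of the massless Nelson model. Condition (H2) is weaker than the spectral hypothesis of \cite{CM1}; in particular, it contains no Diophantine bound.

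Here are examples. Let $\Lambda$ be bounded, $\zeta=1$, and $\widehat w_0$ nowhere zero. For generic bounded $V$ the eigenvalues are simple and rationally independent \cite{MS}, so their differences are distinct. This persists under the dilation $(\Lambda,V)\mapsto(\ell\Lambda,\ell^{-2}V(\cdot/\ell))$. After dilation, $\Gamma_{jl}$ vanishes only if $|E_j-E_l|/\ell$ is a zero of the nonzero analytic function $R\mapsto\int_{S^2}|\widehat{\chi_j\chi_l}(R\theta)|^2d\theta$. Hence (H2) holds for all but countably many $\ell$.
\end{remark}

For $k\ge1$ let $\Gamma_k^*=\max_{j<k}\Gamma_{jk}$.

\begin{theorem}[BEC formation from arbitrary initial states]\label{thm:main}
Assume (H1)--(H3). Let $E\ge E_0$, $K=\max\{k:E_k\le E\}$, and
\[
C_*>\sum_{k=1}^K\frac1{\Gamma_k^*}.
\]
For every $\eps>0$ there are $\eta_0>0$ and $N_0$ with the following property. For all $0<\eta\le\eta_0$, all $N\ge N_0$, and every unit vector $\psi$ in the spectral subspace $\{\sum_ih_i\le NE\}$,
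\begin{equation}\label{eq:main}
\av{\chi_0,\gamma_t\chi_0}\ge1-\eps\qquad\text{for all }t\ge C_*\,\eta^{-2}\log N .
\end{equation}
\end{theorem}

The theorem covers the excited condensates $\chi_k^{\otimes N}$, arbitrary correlated states, and states in which the bosons are spread evenly over any fixed number of excited levels. In the last case the largest eigenvalue of $\gamma_t$ can be below $\eps$ initially, and it is above $1-\eps$ later.

\begin{theorem}[Optimality of the time scale]\label{thm:lower}
Assume (H1)--(H3). There is a constant $C$ such that for all $0<\eta\le1$, $N\ge1$ and $t\ge0$, there is a unit vector $\varphi\in\operatorname{span}\{\chi_0,\chi_1\}$ for which $\psi=\varphi^{\otimes N}$ gives
\[
\av{\chi_0,\gamma_t\chi_0}\le CN^{-1/2}e^{C\eta^2t}.
\]
\end{theorem}

Thus, if $E\ge E_1$, the time after which all states of energy at most $NE$ have condensed into the ground level is of the exact order $\eta^{-2}\log N$. The uniformity in Theorem \ref{thm:main} also allows the three limits of \cite{CM2} to be taken simultaneously.

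\begin{corollary}[Complete BEC in the joint limit]\label{cor}
Let $\eta_N\to0$ at any rate as $N\to\infty$, and let $\eta_N^2t_N/\log N\to\infty$. Let the bosons start in density matrices $\varrho_N$ with $\sup_NN^{-1}\operatorname{Tr}(\varrho_N\sum_ih_i)<\infty$, and the field in the vacuum. Then
\[
\lim_{N\to\infty}\ \sup_{t\ge t_N}\ \operatorname{Tr}\big|\gamma_t-|\chi_0\rangle\langle\chi_0|\big|=0 .
\]
\end{corollary}

\begin{remark}
We need the interaction region to be bounded. This includes any container with the translation invariant coupling, and any confining potential on $\R^3$ with a spatial cutoff in the coupling. It does not include $\Lambda=\R^3$ with $\zeta=1$, which is the setting of \cite{CM1,CM2}, because the memory kernel in Lemma \ref{lem:kernel} is then not integrable. Those papers also allow an incoming coherent field, whereas we start from the vacuum. We do not claim that the constant $C_*$ is optimal.
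\end{remark}

\subsection{Further background}

\subsubsection{Mean field limits}
The mean field limit of the Nelson model was established in \cite{Fa,AF,LP}, and corrections to it in \cite{FLMP}. These results concern bounded times, or have error bounds which grow at least exponentially in time. For nonlinear Schr\"odinger equations, selection of the ground state by radiation damping goes back to \cite{SW,TY}.

\subsubsection{Kinetic and Markovian models}
Condensation has been analyzed for kinetic equations \cite{BSP,EV}, in which irreversibility is part of the model. For fixed $N$, the weak coupling limit leads to a Markovian master equation \cite{Da}. For two-level atoms, such an equation predicts the logarithmic delay of Dicke superradiance \cite{Di,GH}, which in our units is $(2\Gamma_{01}\eta^2)^{-1}\log N$. This is the physical origin of the time scale in \eqref{eq:main}. We make no Markov approximation.

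\subsubsection{Rayleigh scattering}
Relaxation to the ground state and asymptotic completeness for a fixed finite-level system, weakly coupled to massless bosons, were proved in \cite{DK,DGK}. The allowed coupling there depends on the system, and the results are not uniform in $N$.

\subsubsection{Methods}
The monotonicity of partial sums of occupations is taken from \cite{CM1}. We eliminate the field by the closed time path formalism \cite{Sc,FV,Ke}. Commutator bounds were used for mean field dynamics in \cite{ES}. Products of logarithmically many cutoffs are a tool of semiclassical analysis in finite dimensions \cite{An,NZ}. Lemma \ref{lem:lin} is an estimate of Lyapunov--Perron type. To our knowledge, the escape estimate of Proposition \ref{prop:escape} and its proof are new.

\subsection{Organization of the paper}
Section \ref{sec:eq} derives exact equations for time-ordered correlations. Section \ref{sec:bec} states two propositions, on the monotone flow of occupations and on the escape from excited condensates, and deduces Theorem \ref{thm:main} from them. They are proved in Sections \ref{sec:flow} and \ref{sec:escape}. Section \ref{sec:lower} proves Theorem \ref{thm:lower}. The appendices contain the a priori bounds and the analysis of the linearized equation.

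\section{Analysis of the many-body equations}\label{sec:eq}

Constants never depend on $N$, $\eta$, $\psi$ or time. For an operator $o$ on $\mathfrak h$ we write $o_{ab}=\av{\chi_a,o\chi_b}$ and $X(o)=N^{-1}\sum_{i=1}^No_i$. Functions on $\Lambda$ are identified with multiplication operators. We set
\[
e_{ab}=|\chi_a\rangle\langle\chi_b|,\qquad P_k=\sum_{j\le k}e_{jj},\qquad p_j=X(e_{jj}),\qquad m_k=X(P_k).
\]
We will often use
\begin{equation}\label{eq:comm}
[X(o),X(o')]=N^{-1}X([o,o']),\qquad \|[F(A),A']\|\le C_F\|[A,A']\|.
\end{equation}
The second bound holds for bounded $A=A^*$ and $F\in C_c^\infty(\R)$, by the Fourier representation of $F(A)$.

\subsection{Memory kernel and Fermi Golden Rule}

Let $G_t(x,y)=\av{g_x,e^{-it\omega}g_y}$. This kernel is symmetric in $x,y$, and $G_{-t}=\overline{G_t}$.

\begin{lemma}\label{lem:kernel}
One has $g_x=\sum_\alpha f_\alpha(x)g_\alpha$, with real functions $|f_\alpha|\le1$, and
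\[
\sum_\alpha\|(1+\omega^{-1/2})g_\alpha\|<\infty,\qquad
\sum_{\alpha,\alpha'}|\av{g_\alpha,e^{-it\omega}g_{\alpha'}}|\le C(1+|t|)^{-2}.
\]
\end{lemma}

\begin{proof}
Take a smooth function $\widetilde\zeta$, compactly supported in an open cube and equal to $1$ where $\zeta\ne0$. Expand $\widetilde\zeta(x)e^{-i\xi\cdot x}=\sum_\alpha c_\alpha(\xi)u_\alpha(x)$ in the real trigonometric system of the cube, with $|u_\alpha|\le1$. For every $n$, each derivative of $c_\alpha$ is $O((1+|\xi|)^n(1+|\alpha|)^{-n})$. Put $f_\alpha=\zeta u_\alpha$ and $g_\alpha=\widehat wc_\alpha$. The first bound follows. In polar coordinates,
$\av{g_\alpha,e^{-it\omega}g_{\alpha'}}=\int_0^\infty e^{-itR}R^{2-2\nu}F_{\alpha\alpha'}(R)\,dR$,
where the Schwartz seminorms of $F_{\alpha\alpha'}$ are summable in $\alpha,\alpha'$. Since $2-2\nu\in\{1,2\}$, two integrations by parts give the second bound.
\end{proof}

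Thus $G_t$ is a superposition of products $f(x)f'(y)$, with real $|f|,|f'|\le1$, whose coefficients have total variation at most $C(1+|t|)^{-2}$. By Fourier inversion, $v(x-y)$ is such a superposition with $f=f'$ and finite total variation. All kernels below are understood through these representations. The retarded kernel is the measure
\begin{equation}\label{eq:K}
\cK(d\sigma)=v(x-y)\,\delta_0(d\sigma)+2\im G_\sigma(x,y)\,d\sigma,\qquad \sigma\ge0 .
\end{equation}
Let $\cK_{ab,cd}$ be its integral against $\chi_a(x)\chi_b(x)\chi_c(y)\chi_d(y)$, and put
\[
M_{ab}=\int e^{i\sigma(E_a-E_b)}\,\cK_{ab,ab}(d\sigma).
\]
Inverting the sine transform in $\sigma$, we find
\begin{equation}\label{eq:FGR}
M_{ba}=\overline{M_{ab}},\qquad \im M_{ab}=-\sgn(a-b)\,\Gamma_{ab}\quad(a\ne b),\qquad \sup_{a,b}|M_{ab}|<\infty .
\end{equation}

\subsection{Time-ordered correlations}

Fix $\Psi_0=\psi\otimes\Omega_f$ with $\|\psi\|\le1$. A \emph{word at time $t$} is a vector
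\[
\Xi=U(t-s_n)A_nU(s_n-s_{n-1})\cdots A_1U(s_1)\Psi_0,\qquad 0\le s_1\le\dots\le s_n\le t,
\]
where the \emph{insertions} $A_i$ are contractions on $\HN$. A \emph{frame} consists of a word $\Xi$ at some time $t_1$ and a contraction $B$ on $\HN$.

A \emph{letter} is a symbol $X_s^+(o)$ or $X_s^-(o)$ with $0\le s\le t_1$ and $\|o\|\le1$. A \emph{monomial} $\cM$ is a finite product of letters, and $\deg\cM$ is their number. In a given frame we define
\[
\av{\cM}=\av{\Xi^-,B\,\Xi^+}.
\]
Here $\Xi^+$ arises from $\Xi$ by inserting $X(o)$ at time $s$ for each letter $X_s^+(o)$, and $\Xi^-$ by inserting $X(o^*)$ at time $s$ for each letter $X_s^-(o)$. At equal times, letters act after the insertions of the frame, and the leftmost letter acts last. Clearly $|\av\cM|\le1$. We extend $\av\cdot$ linearly in each $o$, and to \emph{polynomials}, by which we mean integrals of monomials against finite complex measures. The total variation of the measure is the \emph{mass} of the polynomial.

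It is convenient to use formal densities $\rho_s^\pm$, with $\int f\rho_s^\pm=X_s^\pm(f)$. For a product kernel $Q=f(x)f'(y)$ we put
\[
Q\rho_s^\pm=f\,X_s^\pm(f'),\qquad X_t^+\big([Q\rho^\pm_s,o]\big)=X_t^+([f,o])\,X^\pm_s(f'),
\]
and likewise for $X_t^-$. We extend this to superpositions by linearity. Define
\begin{align}
W_t^+&=v\rho_t^+-i\int_0^t\big(G_{t-s}\rho_s^+-\overline{G_{t-s}}\rho_s^-\big)ds-i\int_t^{t_1}G_{s-t}(\rho_s^+-\rho_s^-)\,ds,\label{eq:W+}\\
W_t^-&=v\rho_t^--i\int_0^t\big(G_{t-s}\rho_s^+-\overline{G_{t-s}}\rho_s^-\big)ds-i\int_t^{t_1}\overline{G_{s-t}}(\rho_s^+-\rho_s^-)\,ds.\label{eq:W-}
\end{align}
Their masses are bounded uniformly in $t$ and $t_1$, and
\begin{equation}\label{eq:Wdiff}
W_t^+-W_t^-=\int_{[0,t_1-t]}\cK(d\sigma)\,(\rho^+_{t+\sigma}-\rho^-_{t+\sigma}).
\end{equation}

\begin{lemma}[Equations of motion]\label{lem:eom}
Let $W_*$ be a bounded real function, $h_*=h+\eta^2W_*$, and $o(t)=e^{-ith_*}oe^{ith_*}$. Between the times of the insertions and letters of $\Xi$ and $\cM$,
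\begin{equation}\label{eq:eom}
\frac{d}{dt}\av{X_t^\pm(o(t))\,\cM}=\eta^2\big\langle X_t^\pm\big(i[W_t^\pm-W_*,o(t)]\big)\,\cM\big\rangle ,
\end{equation}
where the two letters at time $t$ in the term containing $v$ are symmetrized. When $t$ passes an operator $A$ inserted in $\Xi^\pm$, the expectation jumps. The jump is obtained by deleting the moving letter and replacing $A$ by $[X(o(t)),A]$ in $\Xi^+$, respectively by $[X(o(t)^*),A]$ in $\Xi^-$.
\end{lemma}

\begin{proof}
We work in the interaction picture of $\sum_ih_i+H_f$. The interaction is bounded relative to $(\cN_f+1)^{1/2}$, where $\cN_f$ is the photon number, and it changes $\cN_f$ by at most one. Hence the Dyson series of any word converges in the graph norm of every power of $\cN_f$. This justifies the following computations.

The jump rule is immediate. The derivative inserts the commutator of $X(o(t))$ with the interaction. By \eqref{eq:comm}, this gives the terms with $v$ and $W_*$, and in addition
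\[
\eta N^{-1/2}\sum_\alpha\big(a(g_\alpha)+a^*(g_\alpha)\big)X(i[f_\alpha,o(t)]).
\]
Field operators commute with all insertions and with $B$, and $a(g)\Psi_0=0$. Duhamel's formula therefore gives, for any word $\Xi'$ at time $t$,
\begin{equation}\label{eq:pull}
a(g)\Xi'=-i\eta\sqrt N\sum_{\alpha}\int_0^t\av{g,e^{-i(t-s)\omega}g_{\alpha}}\,\Xi'_{\alpha,s}\,ds,
\end{equation}
where $\Xi'_{\alpha,s}$ is $\Xi'$ with $X(f_\alpha)$ inserted at time $s$.

Consider the sign $+$. By \eqref{eq:pull}, the annihilation operator contributes $-i\int_0^tG_{t-s}\rho_s^+ds$ to $W_t^+$. We commute the creation operator forward to time $t_1$, which produces $-i\int_t^{t_1}G_{s-t}\rho_s^+ds$. There it acts on $\Xi^-$ as $a(e^{-i(t_1-t)\omega}g_\alpha)$, and \eqref{eq:pull} produces $i\int_0^{t_1}\overline{G_{t-s}}\rho_s^-ds$. These terms add up to \eqref{eq:W+}. The sign $-$ follows by complex conjugation.
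\end{proof}

\subsection{A priori bounds}

The next two lemmas are proved in Appendix \ref{app:apriori}. Let $\pi$ be a spectral projection of $h$, let $q=1-\pi$, and let $0<\delta<\frac15$. Given a constant $c_0>0$, we call a letter $X_s^\pm(o)$ \emph{small} if
\begin{itemize}
\item $\pi o\pi=0$, and
\item the last insertion of the frame at or before time $s$ lies in $[s-c_0\delta^2\eta^{-2},s]$, and has range in $\{X(q)\le3\delta^2\}$.
\end{itemize}
If $\cM$ has $n$ small letters, its \emph{weight} is $\wt\cM=(5\delta)^n$.

\begin{lemma}[Small letters]\label{lem:small}
If $\pi o\pi=0$ and $\|o\|\le1$, then for every vector $\Phi$,
\begin{equation}\label{eq:sqrt}
\|X(o)\Phi\|\le2\,\|(X(q)+N^{-1})^{1/2}\Phi\| .
\end{equation}
There is $c_0>0$, independent of $\pi$ and $\delta$, such that for $N\ge N_0(\delta)$ and in every frame,
\begin{equation}\label{eq:apriori}
|\av\cM|\le4\wt\cM\qquad\text{whenever }\deg\cM\le2\sqrt N .
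\end{equation}
\end{lemma}

We fix this $c_0$. Let $H_b$ denote the sum of the first two terms in \eqref{eq:H}. A \emph{smooth cutoff} is an operator $F(X(\pi))$, where $\pi$ is a spectral projection of $h$ and $F:[0,1]\to[0,1]$ is smooth. Fix $E'>0$ and a finite family of smooth cutoffs, independent of $N$ and $\eta$. A word is \emph{admissible} if $\psi$ lies in the spectral subspace $\{H_b\le NE'\}$, and the word has at most $\log^2N$ insertions, all from this family.

\begin{lemma}[Spectral tightness]\label{lem:tight}
Let $J\ge0$ and $y>E'/E_{J+1}$. For all sufficiently small $\eta$, every admissible word satisfies $\|\1(1-m_J\ge y)\Xi\|\le CN^{-1/2}$.
\end{lemma}

We also recall the Davis--Kahan bound. Let $A,A'$ be semibounded self-adjoint operators with the same domain. Let $P$ be a projection which commutes with $A'$, with $A'\le a$ on its range. Then, for $b>0$,
\begin{equation}\label{eq:DK}
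\|\1(A\ge a+b)P\|\le b^{-1}\|(A-A')P\|.
\end{equation}
Indeed, for $Q=\1(A\ge a+b)$ one has $QP=\int_0^\infty e^{-sA}Q(A-A')Pe^{sA'}ds$.

\section{The many-body cascade and proof of BEC}\label{sec:bec}

The first proposition says that a macroscopic occupation of the levels $0,\dots,k$ grows until these levels hold almost all particles. Its error is a negative power of $N$, so it can be applied logarithmically many times.

\begin{proposition}[Monotone flow]\label{prop:flow}
Let $k\ge0$ and $0<r<\frac14$. There is $\beta>0$ with the following property. For every $T_->0$ there are $c,\eta_0,N_0>0$ such that
\begin{equation}\label{eq:flow}
\big\|\1\big(m_k<\min\{x+\beta T,1-r\}\big)\,U(T\eta^{-2})\,\Xi\big\|\le\|\1(m_k<x)\,\Xi\|+N^{-c}
\end{equation}
for all $\eta\le\eta_0$, $N\ge N_0$, $x\in[r,1-r]$, $T_-\le T\le\log^2N$, and all admissible words $\Xi$.
\end{proposition}

For the second proposition, fix $k\ge1$, choose $j_*<k$ with $\Gamma_{j_*k}=\Gamma_k^*$, and put $z=e_{kj_*}+e_{j_*k}$. Let $\theta:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For a word $\Xi$ define
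\begin{equation}\label{eq:Xin}
\Theta=\theta\Big(\frac{1-p_k}{\delta^2}\Big),\qquad T_0=c_0\delta^2,\qquad \tau=T_0\eta^{-2},\qquad \Xi_n=(\Theta U(\tau))^n\,\Theta\,\Xi .
\end{equation}
Thus $\Xi_n$ is the part of $\Xi$ which stays near the $k$-th condensate for $n$ steps.

\begin{proposition}[Escape estimate]\label{prop:escape}
Let $0<\kappa<\Gamma_k^*$, with $\kappa\ne\Gamma_{jk}$ for all $j<k$. There are $\delta\in(0,\frac15)$, $\eta_0>0$ and $C$ such that for all $L\ge1$, $\eta\le\eta_0$, $N\ge N_0(L)$, and every word $\Xi$,
\[
\big|\av{\Xi_n,e^{iLX(z)}\,\Xi_n}\big|\le\frac CL\qquad\text{whenever }(n-1)T_0\ge\kappa^{-1}\log N .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Choice of constants.} Fix $E'\in(E,E_{K+1})$. By \eqref{eq:DK}, replacing $\psi$ by $\1(H_b\le NE')\psi$ changes $\Psi_t$ by at most $C\eta^2$, and we make this replacement.

For $1\le k\le K$ choose $\kappa_k$ as in Proposition \ref{prop:escape}, with $\sum_k\kappa_k^{-1}<C_*$. Let $\delta_k$ be the corresponding numbers. Let $r<\frac14$ be so small that $3r\le\delta_k^2$ for all $k$, and $1-2r>E'/E_{K+1}$. Let $\vartheta:[0,1]\to[0,1]$ be smooth, equal to $0$ on $[0,r]$ and to $1$ on $[2r,1]$. Our family of cutoffs consists of the operators $\vartheta(m_k)$ and the operators $\Theta$ of \eqref{eq:Xin}, for $k\le K$.

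We use Proposition \ref{prop:flow} for $0\le k\le K$, with a common $\beta\le1$, and with $T_-$ the minimum of $1$ and the numbers $c_0\delta_k^2$. The cutoffs are contractions which commute with every $m_j$. Hence \eqref{eq:flow} can be iterated across them. Below, $C$ is independent of $r$, and $o(1)$ tends to zero as $N\to\infty$ at fixed $r$, uniformly in small $\eta$, in $\psi$, and in time.

Put $u_k(t)=\|\1(m_k<2r)\Psi_t\|$. We claim that there is $C_r$ such that, for $1\le k\le K$ and all $s\ge0$,
\begin{equation}\label{eq:step}
u_{k-1}(s')\le u_k(s)+Cr^{1/8}+o(1),\qquad s'=s+\eta^{-2}\big(\kappa_k^{-1}\log N+C_r\big).
\end{equation}

\emph{Decomposition.} Let $\Xi=U(\beta^{-1}\eta^{-2})\vartheta(m_k)\Psi_s$. It differs from the true state at the same time by at most $u_k(s)$. Define $\Xi_n$ by \eqref{eq:Xin}, and let
\[
\Upsilon_0=(1-\Theta)\Xi,\qquad \Upsilon_n=(1-\Theta)U(\tau)\Xi_{n-1}
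\]
be the discarded parts. We only use $n=O(\log N)$, and we add $1-\Theta$ to the family of cutoffs. Then all these words are admissible. By \eqref{eq:flow}, they lie in $\{m_k\ge1-r\}$ up to errors $O(N^{-c}\log N)$.

\emph{The discarded parts.} On the range of $1-\Theta$ we have $1-p_k\ge\delta_k^2\ge3r$. Since $m_{k-1}=m_k-p_k$, each $\Upsilon_n$ lies in $\{m_{k-1}\ge2r\}$ up to an error $O(N^{-c}\log N)$. By \eqref{eq:flow} this remains true after any further time between $\tau$ and $\eta^{-2}\log^2N$. The sum of all these errors is $o(1)$.

\emph{The surviving part.} Let $n_0=\lceil(\beta T_0)^{-1}\rceil$. By \eqref{eq:flow}, the vector $(\Theta U(\tau))^{n_0}\vartheta(m_{k-1})\Xi_n$ lies in $\{m_{k-1}\ge1-r\}$ up to $o(1)$. It also lies in $\{p_k\ge1-2\delta_k^2\}$. These subspaces are orthogonal, so the vector is $o(1)$. Therefore
\[
\|\Xi_{n+n_0}\|^2\le\|\Xi_n\|^2-\|\1(m_{k-1}\ge2r)\Xi_n\|^2+o(1).
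\]
Let $n_1=1+\lceil(\kappa_kT_0)^{-1}\log N\rceil$, and sum this inequality over $n=n_1+in_0$ with $0\le i<\lceil1/r\rceil$. We find one such $n$ with $\|\1(m_{k-1}\ge2r)\Xi_n\|^2\le r+o(1)$. For this $n$,
\[
\av{\Xi_n,(1-p_k)\Xi_n}=\av{\Xi_n,(m_{k-1}+1-m_k)\Xi_n}\le4r+o(1).
\]
So $\|X(z)\Xi_n\|\le4\sqrt r+o(1)$ by \eqref{eq:sqrt}. Proposition \ref{prop:escape} with $L=r^{-1/4}$ now gives
\[
\|\Xi_n\|^2\le\big|\av{\Xi_n,e^{iLX(z)}\Xi_n}\big|+L\|X(z)\Xi_n\|\le Cr^{1/4}+o(1).
\]
Choose $C_r$ so that $s'$ exceeds the time of $\Xi_n$ by at least $\tau$. Propagated to time $s'$, the vectors $\Xi_n,\Upsilon_0,\dots,\Upsilon_n$ add up to the propagated vector $\Xi$. This proves \eqref{eq:step}.

\emph{Conclusion.} By Lemma \ref{lem:tight}, $u_K(s)=o(1)$ for every $s\ge0$. We apply \eqref{eq:step} for $k=K,\dots,1$, and then \eqref{eq:flow} with $k=0$, $x=2r$, $T=\beta^{-1}$. For large $N$ the total elapsed time is at most $C_*\eta^{-2}\log N$. Since $s$ is arbitrary,
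\[
\|\1(p_0<1-r)\Psi_t\|\le CKr^{1/8}+o(1)\qquad\text{for all }t\ge C_*\eta^{-2}\log N .
\]
As $\av{\chi_0,\gamma_t\chi_0}=\av{\Psi_t,p_0\Psi_t}$, the theorem follows by choosing first $r$, and then $\eta_0$ and $N_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Fix $E$ and $\eps$. For large $N$, $t\ge t_N$ and any unit vector $\psi$, Theorem \ref{thm:main} gives
$\|(1-p_0)^{1/2}\Psi_t\|\le\sqrt\eps+\|\1(X(h)>E)\psi\|$.
Averaging over $\varrho_N$ and using Markov's inequality, we get $1-\av{\chi_0,\gamma_t\chi_0}\le2\eps+C/E$. Finally, $\operatorname{Tr}|\gamma_t-e_{00}|\le2(1-\av{\chi_0,\gamma_t\chi_0})^{1/2}$.
\end{proof}

\section{Convergence analysis: the monotone flow}\label{sec:flow}

\begin{proof}[Proof of Proposition \ref{prop:flow}]
\emph{Step 1: Reduction to a short time.} Choose $J_1>k$ with $E'/E_{J_1+1}<r/4$, and put
\[
\beta=\frac{r^2}4\min_{j\le k<l\le J_1}\Gamma_{jl}.
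\]
Small constants $T_*\le\min\{1,r/(4\beta)\}$ and $\delta$ will be fixed in Step 2. Given $\delta$, choose $J\ge J_1$ with $E'/E_{J+1}<\delta^2$. By subdividing the time interval and decreasing $c$, it suffices to treat $\min\{T_-,T_*/2\}\le T\le T_*$. Define
\[
\Pi=\1(m_k\ge x)\,\1(1-m_{J_1}\le r/4)\,\1(1-m_J\le\delta^2),\qquad
\mathsf b=2\sum_{j\le k<l\le J}\Gamma_{jl}\,p_jp_l .
\]
By Lemma \ref{lem:tight}, $\|(1-\Pi)\Xi\|\le\|\1(m_k<x)\Xi\|+CN^{-1/2}$. So it remains to estimate the contribution of $\Pi\Xi$.

On the range of $\Pi$ we have $m_k+T\mathsf b\ge x+2\beta T$. Indeed, $\mathsf b\ge2\beta$ where $m_k\le1-r/2$, and $m_k\ge x+r/2$ elsewhere. Thus, for every $\mu>0$,
\[
A=e^{-\mu(m_k+T\mathsf b-x-2\beta T)}\,\Pi
\]
is a contraction. Let $t_0$ be the time of $\Xi$, and $t_1=t_0+T\eta^{-2}$. We use the frame given by $U(t_1-t_0)A\Xi$ and $B=1$, and Lemma \ref{lem:small} with $\pi=P_J$. Let $\mathsf b^\pm$ be $\mathsf b$ written in the letters $X_{t_0}^\pm(e_{jj})$, and put
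\[
Y^\pm=X_{t_1}^\pm(P_k)-X_{t_0}^\pm(P_k)-T\,\mathsf b^\pm .
\]

\emph{Step 2: The drift.} We write $\mathcal P\simeq\mathcal P'$ if
\[
|\av{(\mathcal P-\mathcal P')\cM}|\le C_J(1+\deg\cM)^2/N\qquad\text{for every monomial }\cM .
\]
By \eqref{eq:comm}, the order of the letters is irrelevant in such relations. We write $\mathcal O(a)$ for a polynomial of degree at most $4$ and mass at most $C_J$, whose mass is at most $Ca$ when each monomial is counted with its weight. Here $C$ is independent of $J$ and $\delta$.

A letter which moves within $[t_0,t_1]$ meets only other letters, and each jump is at most $2/N$. Let $o^s=e^{i(s-t_0)h}oe^{-i(s-t_0)h}$. Lemma \ref{lem:eom} with $W_*=0$ gives
\begin{equation}\label{eq:freeze}
X_s^\pm(o)\simeq X_{t_0}^\pm(o^s)+\mathcal O(T),\qquad s\in[t_0,t_1].
\end{equation}
Since $B=1$, we have $X_{t_1}^+(o)\simeq X_{t_1}^-(o)$. Hence \eqref{eq:freeze} also holds with opposite signs on the two sides. The same lemma gives
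\[
X_{t_1}^\pm(P_k)-X_{t_0}^\pm(P_k)\simeq\eta^2\int_{t_0}^{t_1}X_t^\pm\big(i[W_t^\pm,P_k]\big)\,dt .
\]
We simplify the right side in four steps.
\begin{enumerate}
\item We discard the letters at times before $t_0$. By Lemma \ref{lem:kernel} these terms have mass at most $C\eta^2\int_0^{\eta^{-2}}(1+t)^{-1}dt\le C\eta$.
\item We move all other letters to $X_{t_0}^\pm$ by \eqref{eq:freeze}, at the cost $\mathcal O(T^2)$. The last integrals in \eqref{eq:W+} and \eqref{eq:W-} then vanish, and the other terms combine to $\cK$.
\item We extend the integral over $\sigma=t-s$ to $[0,\infty)$, at the cost $\mathcal O(\eta)$.
\item We replace each $X_{t_0}^\pm(o)$ by $X_{t_0}^\pm(P_JoP_J)$. The difference is a bounded multiple of a small letter, so the cost is $\mathcal O(\delta T)$.
\end{enumerate}
The result is
\begin{multline*}
\sum_{a,b,c,d\le J}i(\1_{b\le k}-\1_{a\le k})\Big(\eta^2\int_0^{T\eta^{-2}}e^{it(E_a-E_b+E_c-E_d)}dt\Big)\\
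\times\Big(\int e^{-i\sigma(E_c-E_d)}\cK_{ab,cd}(d\sigma)\Big)X_{t_0}^\pm(e_{ab})X_{t_0}^\pm(e_{cd}).
\end{multline*}
Only $a\ne b$ contributes. By (H2), the phase is then constant only for $(c,d)=(b,a)$, and all other terms have total mass at most $C_J\eta^2$. On the bosonic space, $X(e_{ab})X(e_{ba})=p_ap_b+N^{-1}p_a$. For $b\le k<a$, the pairs $(a,b)$ and $(b,a)$ together have the coefficient $iT(M_{ab}-M_{ba})=2T\Gamma_{ab}$, by \eqref{eq:FGR}. These terms reproduce $T\mathsf b^\pm$, and we conclude that
\[
Y:=Y^++Y^-\simeq\mathcal R,\qquad \mathcal R=\mathcal O(T^2+\delta T+\eta+C_J\eta^2).
\]
We choose $T_*$ and $\delta$, then $J$, and then $\eta_0$, so that the weighted mass of $\mathcal R$ is at most $\beta T$.

\emph{Step 3: Exponential moments.} Replace the factors of $Y^n$ by $\mathcal R$ one at a time, and use \eqref{eq:apriori}. For $n\le\sqrt N/2$ this gives
\[
|\av{Y^n}|\le4(\beta T)^n+C_1^n/N,
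\]
where $C_1$ is independent of $n$ and $\mu$. After increasing $C_1$, the same bound holds for larger $n$, because $Y$ has bounded mass. The letters of $Y$ are self-adjoint and commute at equal times. Therefore
\[
\big\|e^{-\mu(m_k-x-2\beta T)}U(t_1-t_0)\Pi\Xi\big\|^2=\sum_{n\ge0}\frac{(-\mu)^n}{n!}\av{Y^n}\le4e^{\mu\beta T}+\frac{e^{C_1\mu}}N .
\]
With $\mu=C_1^{-1}\log N$ we obtain
\[
\|\1(m_k<x+\beta T)U(t_1-t_0)\Pi\Xi\|^2\le5e^{-\mu\beta T}=5N^{-\beta T/C_1}.
\]
Since $T$ is bounded below, this proves \eqref{eq:flow}.
\end{proof}

\section{Escape from the excited condensates}\label{sec:escape}

Fix $k$, $z$ and $\kappa$ as in Proposition \ref{prop:escape}. The mean field potential of the $k$-th condensate is the bounded real function $W_*=\int_{[0,\infty)}\cK(d\sigma)\chi_k^2$. We put $h_*=h+\eta^2W_*$.

Let $I=[t_*,t_1]$ with $t_1-t_*\ge\eta^{-2}$. For a bounded, weak-$*$ measurable family $(D_t)_{t\in I}$ of linear functionals on $\mathcal B(\mathfrak h)$, define
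\[
\varpi(t)=e^{\kappa\eta^2(t_1-t)},\qquad \|D\|_\varpi=\sup_{t\in I}\frac{\|D_t\|}{\varpi(t)},\qquad
\cV_t=\int_{[0,t_1-t]}\cK(d\sigma)\,D_{t+\sigma}.
\]
In the last formula the functional acts on the variable $y$ of the kernel. So $\cV_t$ is a function of $x$, and $\|\cV_t\|_\infty\le C\varpi(t)\|D\|_\varpi$. Finally, let $D^\circ(o)=(i[z,o])_{kk}$.

The next lemma says that $D^\circ$ grows backward in time faster than $\varpi$, and that this growth is stable under perturbations. It is proved in Appendix \ref{app:lin}.

\begin{lemma}[The linearized equation]\label{lem:lin}
There are $C$ and $\eta_0>0$, depending only on $k$, $\kappa$ and the model, such that the following holds for $\eta\le\eta_0$. Let $\lambda\in\C$ and $F\ge0$. Assume that
\begin{equation}\label{eq:bc}
\|D_{t_*}\|\le F\varpi(t_*),\qquad \|D_{t_1}-\lambda D^\circ\|\le F .
\end{equation}
Assume also that for $t,t'\in I$ with $0\le t'-t\le\eta^{-2}$, and $o(s)=e^{-ish_*}oe^{ish_*}$ with $\|o\|\le1$,
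\begin{equation}\label{eq:lin}
\Big|D_{t'}(o(t'))-D_t(o(t))-\eta^2\int_t^{t'}\big(i[\cV_s,o(s)]\big)_{kk}\,ds\Big|\le F\varpi(t).
\end{equation}
Then $|\lambda|+\|D\|_\varpi\le CF$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:escape}]
Let $t_0$ be the time of $\Xi$, and set $t_*=t_0+\tau$ and $t_1=t_0+n\tau$. We take $\eta$ so small that $\tau\ge1/\delta$. We use the frame given by $\Xi_n$ and $B=e^{iLX(z)}$, and Lemma \ref{lem:small} with $\pi=e_{kk}$. For $s\in[t_0,t_1]$ and $\|o\|\le1$ we then have
\begin{equation}\label{eq:center}
X_s^\pm(o)=o_{kk}+2X_s^\pm\big(\tfrac12(o-o_{kk})\big),
\end{equation}
and the last letter is small. In this proof $C$ is independent of $\delta$ and $L$, and $C_\delta$ is independent of $L$. Neither depends on $n$.

For a monomial $\cM$ define the response functional and a modified weight by
\begin{equation}\label{eq:D}
D_t^{\cM}(o)=N\big\langle\big(X_t^+(o)-X_t^-(o)\big)\cM\big\rangle,\qquad [\cM]=2^{\deg\cM}\wt\cM .
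\end{equation}
Adding a letter multiplies $[\cM]$ by at most $2$, and adding a small letter multiplies it by $10\delta$. Put
\[
\cS=\sup_{\deg\cM\le\sqrt N}\frac{|\av\cM|}{[\cM]},\qquad
\cD=\sup_{\deg\cM\le\sqrt N}\frac{\|D^\cM\|_\varpi}{[\cM]} .
\]
Both are finite, since \eqref{eq:apriori} gives
\begin{equation}\label{eq:trivial}
|\av\cM|\le4\wt\cM,\qquad\|D_t^\cM\|\le8N\wt\cM .
\end{equation}
Fix $\cM$ with $\deg\cM\le\sqrt N-1$. We verify the hypotheses of Lemma \ref{lem:lin} for $D^\cM$, with
\begin{equation}\label{eq:F}
\lambda=L\av\cM,\qquad F=\big(C\delta(\cD+L\cS)+C_\delta\big)[\cM].
\end{equation}

\emph{The boundary conditions.} By the assumption on $n$ we have $\varpi(t_*)\ge N$. So the first bound in \eqref{eq:bc} follows from \eqref{eq:trivial}. Next, $B$ is the $N$-fold tensor power of $e^{iLz/N}$. Hence
\[
N[B,X(o)]=B\,X\big(N(o-e^{-iLz/N}oe^{iLz/N})\big)=B\,X\big(iL[z,o]+o'\big),
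\]
with $\|o'\|\le CL^2\|o\|/N$. Thus $D^\cM_{t_1}(o)=\av{X_{t_1}^+(iL[z,o]+o')\cM}$. For $N\ge L^2$, \eqref{eq:center} and \eqref{eq:apriori} give
\[
\|D_{t_1}^\cM-L\av\cM D^\circ\|\le(C\delta L\cS+C)[\cM].
\]

\emph{The jumps.} We apply Lemma \ref{lem:eom} to $t\mapsto D_t^\cM(o(t))$. When $t$ passes a letter of $\cM$, the factor $N$ is cancelled by \eqref{eq:comm}, and that letter is replaced by a bounded multiple of another one. By \eqref{eq:apriori} the jump is at most $C\delta^{-1}\wt\cM$. As $\deg\cM\le2^{\deg\cM}$, all such jumps add up to at most $C\delta^{-1}[\cM]$.

When $t$ passes a cutoff, $\Theta$ is replaced in $\Xi^+$ by $N[X(o(t)),\Theta]$, or in $\Xi^-$ by $N[X(o(t)^*),\Theta]$. By \eqref{eq:comm} these operators have norm at most $C_\delta$. Their ranges lie in $\{1-p_k\le3\delta^2\}$, because $X(o)$ changes $Np_k$ by at most one. The proof of \eqref{eq:apriori} bounds $\Xi^+$ and $\Xi^-$ separately, so it applies, and the jump is at most $C_\delta[\cM]$. An interval of length $\eta^{-2}$ contains at most $1+T_0^{-1}$ cutoffs. Altogether the jumps contribute at most $C_\delta[\cM]$ to \eqref{eq:lin}.

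\emph{The derivative.} Between jumps, \eqref{eq:eom} gives, with $o=o(t)$,
\begin{multline}\label{eq:leibniz}
\eta^{-2}\frac d{dt}D_t^\cM(o(t))=N\big\langle(X_t^+-X_t^-)\big(i[W_t^+-W_*,o]\big)\cM\big\rangle\\
+N\big\langle X_t^-\big(i[W_t^+-W_t^-,o]\big)\cM\big\rangle+O(\wt\cM).
\end{multline}
The last term accounts for the order of the two letters at time $t$ in the terms containing $v$. It is bounded by \eqref{eq:comm} and \eqref{eq:apriori}.

In the first term we apply \eqref{eq:center} to the letters of $W_t^+$ at times in $[t_0,t_1]$. Their scalar parts add up to $\int_{[0,t-t_0]}\cK(d\sigma)\chi_k^2$. Since $t-t_0\ge1/\delta$, this function differs from $W_*$ by at most $C\delta$. For the same reason, the letters at times before $t_0$ have total mass at most $C\delta$. All remaining letters are small. Thus the first term is a superposition of terms $D_t^{\cM'}(i[f,o])$, where $|f|\le1$ and $\cM'$ is $\cM$ with at most one additional letter, and the integral of $[\cM']$ is at most $C\delta[\cM]$. It is therefore bounded by $C\delta\cD[\cM]\varpi(t)$.

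By \eqref{eq:Wdiff}, the second term is a superposition, with the coefficients of $\cK$, of
\[
N\big\langle\big(X_{t+\sigma}^+(f')-X_{t+\sigma}^-(f')\big)\,X_t^-(i[f,o])\,\cM\big\rangle .
\]
We apply \eqref{eq:center} to $X_t^-(i[f,o])$. The scalar part gives exactly $(i[\cV_t,o])_{kk}$, where $\cV_t$ is formed from $D^\cM$. The other part is bounded by $C\delta\cD[\cM]\varpi(t)$, since $\varpi$ is decreasing. Integration over $[t,t']$ proves \eqref{eq:lin} with \eqref{eq:F}.

\emph{Conclusion.} Lemma \ref{lem:lin} yields
\[
L|\av\cM|+\|D^\cM\|_\varpi\le\big(C\delta(\cD+L\cS)+C_\delta\big)[\cM].
\]
If $\sqrt N-1<\deg\cM\le\sqrt N$, the same inequality follows from \eqref{eq:trivial}, as soon as $4L+8N\le2^{\sqrt N-1}$. Taking suprema, we obtain
\[
\cD+L\cS\le2C\delta(\cD+L\cS)+2C_\delta .
\]
We now fix $\delta$ with $2C\delta\le\frac12$. Then $L\cS\le4C_\delta$, and the empty monomial gives the assertion.
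\end{proof}

\section{Lower bound on the condensation time}\label{sec:lower}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Denote the given time by $t_1$. Consider the mean field equation with the field eliminated,
\[
i\partial_t\varphi_t=(h+\eta^2W_t^{\rm mf})\varphi_t,\qquad W_t^{\rm mf}=\int_{[0,t]}\cK(d\sigma)|\varphi_{t-\sigma}|^2,\qquad\varphi_0=\varphi .
\]
The potential is real, and it is locally Lipschitz as a map from $C([0,t];L^2)$ to $L^\infty$. By the contraction principle and conservation of mass, there is a unique global solution. It is a continuous and odd function of $\varphi$. Hence $\varphi\mapsto\av{\chi_0,\varphi_{t_1}}$ is a continuous odd map from the unit sphere $S^3$ of $\operatorname{span}\{\chi_0,\chi_1\}$ to $\C$. By the Borsuk--Ulam theorem it has a zero, and we take this as $\varphi$. It remains to compare $\gamma_{t_1}$ with $\varphi_{t_1}$.

We use the frame $\Xi=\Psi_{t_1}$, $B=1$. With $D^\cM$ as in \eqref{eq:D}, let
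\[
d(t)=\sup_{t\le s\le t_1}\ \sup_{\cM}\ 2^{-\deg\cM}\|D_s^\cM\|\le2N .
\]
Here $D_{t_1}^\cM=0$, and the jumps add up to at most $C\deg\cM$. Identity \eqref{eq:leibniz} holds with $W_*=0$ and error $O(1)$. Together with \eqref{eq:Wdiff} it gives
$d(t)\le C+C\eta^2\int_t^{t_1}(1+d(s))\,ds$.
Hence $d(0)\le Ce^{C\eta^2t_1}$.

Next, put $\widetilde X_s^\pm(o)=X_s^\pm(o)-\av{\varphi_s,o\varphi_s}$, and let $\widetilde d(t)$ be the supremum of $2^{-\deg\cM}|\av{\widetilde X_s^\pm(o)\cM}|$ over $s\le t$, $\|o\|\le1$, both signs, and all $\cM$. The variance of $X(o)$ in a product state is at most $1/N$. So \eqref{eq:comm} gives $\widetilde d(0)\le CN^{-1/2}$. By Lemma \ref{lem:eom} with $W_*=0$, the derivative of $\widetilde X_t^\pm(o(t))$ between jumps is
\[
\eta^2\widetilde X_t^\pm\big(i[W_t^{\rm mf},o(t)]\big)+\eta^2X_t^\pm\big(i[W_t^\pm-W_t^{\rm mf},o(t)]\big).
\]
The difference $W_t^\pm-W_t^{\rm mf}$ is a superposition, of bounded mass, of letters $\widetilde X_s^\pm$ with $s\le t$, and of differences $X_s^+-X_s^-$ with $s>t$. Therefore
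\[
\widetilde d(t)\le CN^{-1/2}+C\eta^2\int_0^t\Big(\widetilde d(s)+\frac{1+d(0)}N\Big)ds ,
\]
and $\widetilde d(t_1)\le CN^{-1/2}e^{C\eta^2t_1}$. Taking $o=e_{00}$ and the empty monomial proves the theorem.
\end{proof}

\appendix

\section{Proof of the a priori bounds}\label{app:apriori}

\begin{proof}[Proof of Lemma \ref{lem:small}]
Write $o=oq+b$ with $b=qo\pi$. By symmetry, $\|X(oq)\Phi\|\le\|q_1\Phi\|=\|X(q)^{1/2}\Phi\|$. The same bound holds for $b^*=b^*q$. By \eqref{eq:comm},
$\|X(b)\Phi\|^2\le\|X(b^*)\Phi\|^2+N^{-1}\|\Phi\|^2$.
This proves \eqref{eq:sqrt}.

Let $\cN=NX(q)$. Then $e^{\cN}X(o)e^{-\cN}=X(e^qoe^{-q})$ has norm at most $e\|o\|$. Fix a time $s_0$. Consider all words which have an insertion at $s_0$ with range in $\{\cN\le3\delta^2N\}$, and whose later insertions all have the form $X(o)$ with $\|o\|\le1$. Let $m$ be the number of these later insertions. Let $y(t)$ be the supremum of $e^{-m}\|e^\cN\Xi\|$ over all such words at times in $[s_0,t]$. It is finite. Since $\cN$ commutes with $\sum_ih_i+H_f$, we have between insertions
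\[
\frac d{dt}\|e^\cN\Xi\|\le C\eta^2N\|e^\cN\Xi\|+C\eta\sqrt N\sum_\alpha\|e^\cN a(g_\alpha)\Xi\|\le C\eta^2Ne^m\,y(t).
\]
In the first inequality we moved the creation operators to the other side of the scalar product. In the second we used \eqref{eq:pull} and Lemma \ref{lem:kernel}. The later insertions do not increase $e^{-m}\|e^\cN\Xi\|$. Gronwall's inequality thus gives $y(t)\le\exp(3\delta^2N+CN\eta^2(t-s_0))$.

Put $c_0=1/C$. For $t-s_0\le c_0\delta^2\eta^{-2}$, $m\le2\sqrt N$ and $N\ge N_0(\delta)$, it follows that
\[
\|\1(X(q)>5\delta^2)\Xi\|\le e^{-\delta^2N/2}.
\]
By \eqref{eq:sqrt}, a small letter acting on such a word satisfies
$\|X(o)\Xi\|\le5\delta\|\Xi\|+e^{-\delta^2N/2}$.
All other operations are contractions. If $\Xi^\pm$ contains $n_\pm\le2\sqrt N$ small letters, we obtain
\[
\|\Xi^\pm\|\le(5\delta)^{n_\pm}+n_\pm e^{-\delta^2N/2}\le2(5\delta)^{n_\pm}
\]
for $N\ge N_0(\delta)$. This proves \eqref{eq:apriori}.
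\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tight}]
Completing the square in the field gives
\begin{equation}\label{eq:coercive}
H/N\ge X(h)+H_f/(2N)-C\eta^2 .
\end{equation}
Let $R=(H/N+C+1)^{-1}$, with the same $C$. For a spectral projection $\pi$ of $h$, the commutator $[H,X(\pi)]$ equals
$\eta N^{-1/2}\sum_\alpha(a(g_\alpha)+a^*(g_\alpha))X([f_\alpha,\pi])$,
up to an operator of norm $O(\eta^2)$. By \eqref{eq:coercive} and Lemma \ref{lem:kernel}, $\|[H,X(\pi)]R\|\le C$. Hence $\|[R,X(\pi)]\|\le C/N$.

Choose $y'<y$ and $b>0$ with $E'+3b<y'E_{J+1}$. Let $Q$ be a smooth function of $H/N$ with values in $[0,1]$, equal to $1$ below $E'+b$ and to $0$ above $E'+2b$. It is a smooth function of $R$. Applying \eqref{eq:comm} twice, we see that its commutator with any smooth cutoff is $O(1/N)$.

We apply \eqref{eq:DK} with $A=H/N$, $A'=(H_b+H_f)/N$, and $P$ the projection onto $\{H_b\le NE'\}\otimes\Omega_f$. This gives $\|(1-Q)\Psi_0\|\le CN^{-1/2}$. As $Q$ commutes with $U(t)$, every admissible word satisfies $\|(1-Q)\Xi\|\le CN^{-1/2}$.

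Since $X(h)\ge E_{J+1}(1-m_J)$, \eqref{eq:coercive} implies for small $\eta$ that
\[
\|\1(1-m_J\ge y')Q\|^2\le\frac{E'+3b}{y'E_{J+1}}=:\varkappa^2<1 .
\]
Let $S$ be a smooth cutoff, equal to $1$ where $1-m_J\ge y$ and to $0$ where $1-m_J\le y'$. Then
\[
\|S\Xi\|\le\|QS\Xi\|+CN^{-1/2}\le\varkappa\|S\Xi\|+CN^{-1/2},
\]
and the lemma follows.
\end{proof}

\section{The linearized equation and proof of Lemma \ref{lem:lin}}\label{app:lin}

\begin{proof}[Proof of Lemma \ref{lem:lin}]
Fix $J>k$. Constants $C$ do not depend on $J$. By dominated convergence in the representation of $\cK$, there are numbers $\eps_J\to0$ such that
\begin{equation}\label{eq:epsJ}
\|(1-P_J)\cV_t\chi_k\|+\|(1-P_J)\overline{\cV_t}\chi_k\|\le\eps_J\|D\|_\varpi\varpi(t).
\end{equation}
We write $\cE$ for any quantity bounded by $CF+(C\eps_J+C_J\eta)(\|D\|_\varpi+F)$. It suffices to show $\|D\|_\varpi\le\cE$. Indeed, we then choose $J$ large and $\eta$ small, and use $|\lambda|\le\|D\|_\varpi+F$.

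By perturbation theory for simple eigenvalues, there is a unitary $S$ with $\|S-1\|\le C_J\eta^2$ such that $\chi_0,\dots,\chi_J$ are eigenvectors of $S^*h_*S$. Replacing $D_t$ by $D_t(S\,\cdot\,S^*)$ and $h_*$ by $S^*h_*S$ only changes $F$ to $\cE$ in the hypotheses. So we may assume that $h_*\chi_j=E_j^*\chi_j$ for $j\le J$, with $|E_j^*-E_j|\le C\eta^2$.

Let $P'=P_J-e_{kk}$ and $\mathsf Po=e_{kk}oP'+P'oe_{kk}$. The projection $\mathsf P$ has norm at most $2$, and it commutes with the evolution generated by $h_*$.

\emph{The complementary modes.} Let $\mathsf Po=0$ and $\|o\|\le1$. Then $D^\circ(o)=0$, and
\[
([\cV_t,o])_{kk}=\av{\chi_k,\cV_t(1-P_J)o\chi_k}-\av{\chi_k,o(1-P_J)\cV_t\chi_k},
\]
which is bounded by \eqref{eq:epsJ}. We sum \eqref{eq:lin} over consecutive intervals from $t$ to $t_1$. The weights form a geometric series, and we get
\begin{equation}\label{eq:compl}
\|D\circ(1-\mathsf P)\|_\varpi\le\cE .
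\end{equation}

\emph{Averaging.} For $j\le J$, $j\ne k$, put $y_j^+(t)=D_t(e_{kj})$ and $y_j^-(t)=D_t(e_{jk})$. The Euclidean norm of $y=(y_j^\pm)$ is equivalent to $\|D_t\circ\mathsf P\|$, with absolute constants. Fix an interval $[t,t']\subseteq I$ of length at most $\eta^{-2}$. On it, $\varpi$ varies by at most the factor $e^\kappa$. Let $\widetilde y$ solve
\begin{equation}\label{eq:ytilde}
\partial_s\widetilde y_j^\pm=\pm i(E_k^*-E_j^*)\,\widetilde y_j^\pm\mp i\eta^2(\cV_s)_{jk},\qquad \widetilde y(t')=y(t').
\end{equation}
By \eqref{eq:lin}, $|\widetilde y-y|\le\cE\varpi$ on $[t,t']$.

We now express $\cV_s$ through $\widetilde y(s)$, using $\sum_j|(\cV_s)_{jk}|^2\le\|\cV_s\|_\infty^2$. The times $s+\sigma>t'$ contribute at most $C(1+t'-s)^{-1}\|D\|_\varpi\varpi$ to $\cV_s$. At the other times we drop $D\circ(1-\mathsf P)$ and replace $y$ by $\widetilde y$, at the cost $\cE\varpi$, by \eqref{eq:compl}. Moreover, \eqref{eq:ytilde} gives
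\[
\big|\widetilde y_l^\pm(s+\sigma)-e^{\pm i\sigma(E_k-E_l)}\widetilde y_l^\pm(s)\big|\le C_J\eta^2\sigma\,(\|D\|_\varpi+F)\varpi .
\]
After this substitution we extend the integral over $\sigma$ to $[0,\infty)$. Since $\eta^2\log(1+\eta^{-2})\le C\eta$, we obtain
\[
(\cV_s)_{jk}=\sum_{l,\pm}\widetilde y_l^\pm(s)\int e^{\pm i\sigma(E_k-E_l)}\cK_{jk,lk}(d\sigma)+R_j(s),\qquad
\eta^2\int_t^{t'}|R(s)|\,ds\le\cE\varpi(t).
\]
Thus $\partial_s\widetilde y=(i\Omega+\eta^2A)\widetilde y$, up to a term of integral at most $\cE\varpi(t)$. Here $\Omega$ is diagonal with entries $\pm(E_k-E_j)$, and $\|A\|\le C_J$. The diagonal entries of $A$ are $-iM_{kj}$ and $iM_{jk}$, up to purely imaginary terms. By \eqref{eq:FGR}, both have real part $-\sgn(k-j)\Gamma_{jk}$, which is bounded uniformly in $j$.

By (H2) the entries of $\Omega$ are distinct. So $i\Omega+\eta^2A$ is conjugate, by a matrix $1+O_J(\eta^2)$, to a diagonal matrix $i\Omega+\eta^2A^{\rm diag}+O_J(\eta^4)$. Duhamel's formula gives
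\begin{equation}\label{eq:averaged}
\big|y(t')-e^{(t'-t)(i\Omega+\eta^2A^{\rm diag})}y(t)\big|\le\cE\varpi(t).
\end{equation}

\emph{The dichotomy.} Let $y^{\rm f}$ consist of the components with $j<k$ and $\Gamma_{jk}>\kappa$, and let $y^{\rm s}$ consist of the others. Put $\sigma_0=\min\{\kappa,\min_{j<k}|\Gamma_{jk}-\kappa|\}>0$. Then \eqref{eq:averaged} implies
\[
\frac{|y^{\rm f}(t')|}{\varpi(t')}\le e^{-\sigma_0\eta^2(t'-t)}\frac{|y^{\rm f}(t)|}{\varpi(t)}+\cE,\qquad
\frac{|y^{\rm s}(t)|}{\varpi(t)}\le e^{-\sigma_0\eta^2(t'-t)}\frac{|y^{\rm s}(t')|}{\varpi(t')}+\cE .
\]
We iterate the first inequality forward from $t_*$, using the first bound in \eqref{eq:bc}. The only nonzero components of $D^\circ$ have $j=j_*$, and $\Gamma_{j_*k}>\kappa$. So the second bound in \eqref{eq:bc} gives $|y^{\rm s}(t_1)|\le\cE$, and we iterate the second inequality backward from $t_1$. This yields $|y(t)|\le\cE\varpi(t)$ on $I$. Together with \eqref{eq:compl}, it proves $\|D\|_\varpi\le\cE$.
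\end{proof}

\end{document}
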